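\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremO}{Theorem O}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\disc}{disc}

\title[Hyperplane sections of diagonal cubics]
{Rational points on hyperplane sections of diagonal cubic hypersurfaces}
\author{Claude}
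\date{Autonomous unpublished manuscript}

\subjclass[2020]{11D72 (primary), 11E76, 11G05, 14G12 (secondary)}

\begin{document}

\begin{abstract}
We show that the equations $\sum a_ix_i^3=\sum b_ix_i=0$, with integer coefficients and all $b_i\neq 0$, have a non-trivial integer solution as soon as there are eight variables. The number eight is best possible. The proof uses the Selmer converse theorem for elliptic curves over $\Q$, recently announced by OpenAI.
\end{abstract}

\maketitle

\section{Introduction}

Two conjectures have guided the study of cubic forms in $m$ variables over $\Q$. The first says that there is a non-trivial zero whenever $m\geq 10$. Davenport \cite{Dav} proved this for $m\geq 16$, and Heath-Brown \cite{HB} for $m\geq 14$. Browning \cite{Bro} reached $m\geq 13$ for forms that split off a form, and Xue and Dai \cite{XD} reached $m\geq 11$ for forms that split off two forms. The full conjecture is now a theorem of Bonolis, Browning, Glas and Wang \cite{BBGW}.

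The second conjecture is the Hasse principle for non-singular forms with $m\geq 5$. Hooley proved it for $m=9$ in \cite{Hoo88}, and for $m=8$ in \cite{Hoo14} under a Riemann hypothesis for Hasse--Weil $L$-functions. Below nine variables, unconditional progress on non-singular forms has rested on a splitting of the form. The model result is due to Baker.

\begin{theoremB}[\cite{Bak}]
Every diagonal cubic form over $\Q$ in at least seven variables has a non-trivial rational zero.
\end{theoremB}

Swinnerton-Dyer \cite{SD} obtained the Hasse principle for diagonal forms with $m\geq 5$, assuming the finiteness of certain Tate--Shafarevich groups over quadratic fields.

The simplest cubic forms that come with no splitting are hyperplane sections of diagonal ones. They correspond to the systems
\begin{equation}\label{system}
a_1x_1^3+\cdots+a_nx_n^3=b_1x_1+\cdots+b_nx_n=0,
\end{equation}
so that $m=n-1$. Br\"udern and Robert \cite{BR} treated \eqref{system} by the circle method for $n\geq 10$, and Wooley \cite{Woo} sharpened the underlying mean value estimates. This is again the range $m\geq 9$. In this paper we determine how many variables are really needed.

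\begin{theorem}\label{TH1}
Let $n\geq 8$. Let $a_1,\ldots,a_n$ be integers and let $b_1,\ldots,b_n$ be non-zero integers. Then \eqref{system} has a non-trivial solution in integers.
\end{theorem}

The statement is false for $n=7$. Indeed, take
\[
(x_1^3+2x_2^3)+7(x_3^3+2x_4^3)+49(x_5^3+2x_6^3)+343x_7^3=x_1+\cdots+x_7=0.
\]
As $2$ is not a cube modulo $7$, the cubic equation forces $7$ to divide $x_1,\ldots,x_6$. The linear equation then forces $7\mid x_7$, so there is no primitive solution.

\begin{corollary}\label{CO1}
Let $n\geq 7$ and let all $a_i,b_i$ be non-zero integers. For any $A\in\Q$ and $B\in\Q^\ast$, the equations $\sum a_ix_i^3=A$ and $\sum b_ix_i=B$ have a common solution in rational numbers.
\end{corollary}

For $n=8$ the number of variables in \eqref{system} is exactly twice the sum of the degrees. Even square-root cancellation on the minor arcs would then fall just short, and we do not use the circle method in the main argument. Its place is taken by the following result, which we quote from a recent preprint.

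\begin{theoremO}[\cite{OAI}]
Let $E$ be an elliptic curve over $\Q$ whose $p^\infty$-Selmer group has corank $0$ or $1$ for some prime $p$. Then the rank of $E(\Q)$ equals this corank, and $\Sha(E/\Q)$ is finite.
\end{theoremO}

The idea is to look for split surfaces $f(z_1,z_2)+g(z_3,z_4)=0$ inside the cubic fivefold $X$ defined by \eqref{system}. The obvious ones come from partitions of the variables, but these can all be locally insoluble (see \S6). We construct instead a rationally parametrized family of split surfaces on $X$, and we show that for every prime $p$ some member has a $p$-adic point. These are the two new steps.

A suitable member is then shown to have a rational point by Swinnerton-Dyer's descent \cite{SD}. We carry out the descent with the twisting technique of Mazur and Rubin \cite{MR}, much as Harpaz and Skorobogatov \cite{HS} do for Kummer varieties. Colliot-Th\'el\`ene and Skorobogatov \cite{CTSk} have already used Theorem O to make other instances of Swinnerton-Dyer's method unconditional.

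The family is constructed in \S2, and its $p$-adic points are studied in \S3. The descent occupies \S4. In \S5 we prove Theorem \ref{TH1} and Corollary \ref{CO1}, and in \S6 we explain what is left open.

Throughout, $\nu$ denotes the valuation on $\Q_p$, and $\omega$ a primitive cube root of unity. A form is isotropic over a field if it has a non-trivial zero there.

\section{Geometric results on split surfaces}

In \S2 and \S3 we take $n=8$, all $b_i=1$, and all $a_i$ non-zero integers. We assume, for a contradiction, that $X(\Q)=\emptyset$. In particular the $a_i$ are distinct. The product of $-3a_4a_5$, $-3a_4a_6$ and $-3a_5a_6$ is negative, so after renumbering we may suppose that
\begin{equation}\label{nonsquare}
-3a_5a_6\ \text{is not a square}.
\end{equation}
Put
\[
C(\bx)=\sum_{i=1}^8a_ix_i^3,\qquad T(\bx,\by,\bz)=\sum_{i=1}^8a_ix_iy_iz_i,\qquad I=\{1,\ldots,6\}.
\]
Let $\be_1,\ldots,\be_8$ be the standard basis, and let $V$ be the hyperplane $\sum x_i=0$. For a set $K$ of indices, let $V_K$ be the space of vectors in $V$ supported on $K$.

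\begin{lemma}\label{LE1}
(i) Let $W\subseteq V$ be a subspace defined over $\Q$, with $\dim W\geq 4$. Then $C|_W$ is absolutely irreducible. If it is isotropic over $\Q_p$, its $\Q_p$-zeros are Zariski dense in the hypersurface that it defines.

(ii) If $|K|=5$, the surface $C=0$ in $\PP(V_K)$ contains only finitely many lines over $\overline{\Q}$.

(iii) If $|K|=4$, the curve $C=0$ in $\PP(V_K)$ contains no line over $\overline{\Q}$.
\end{lemma}

\begin{proof}
(i) The hypersurface has no rational point, so it is geometrically integral and not a cone, by \cite[Lemma 1]{Bro}. A singular $\Q_p$-point is therefore a double point, and a general line through it meets the hypersurface again in a smooth $\Q_p$-point. Density follows from the implicit function theorem.

(ii) A cubic surface without rational points is non-singular or has just three conjugate double points \cite[\S2]{Bro}. Such a surface has finitely many lines \cite{BW}.

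(iii) A geometrically reducible plane cubic without rational points consists of three conjugate, non-concurrent lines. Its polar conic at any point off the curve is then non-singular. But for $i,j\in K$ the polar conic at $\be_i-\be_j$ is $a_ix_i^2-a_jx_j^2=0$, which is singular.
\end{proof}

\begin{lemma}\label{LE2}
Let $p\geq 5$. Let $G$ be a binary cubic form over $\Z_p$ whose reduction is not a constant multiple of a cube. Then either $G$ is isotropic, or its reduction is irreducible and $G$ represents every unit of $\Z_p$.
\end{lemma}

\begin{proof}
If the reduction is reducible, it has a simple root, which lifts. Otherwise let $d$ be a unit. The smooth genus one curve $G=dz^3$ has a point over $\F_p$, necessarily with $z\neq 0$, and this point lifts.
\end{proof}

We now construct the family. Its parameter is $u=(\bt,h)\in\A^9$, where $\bt=(t_1,\ldots,t_6)$ and $h$ is a polynomial of degree at most $2$. Suppose that the $t_i$ are distinct and that no $h(t_i)$ vanishes. Put $D_i=\prod_{j\in I\setminus\{i\}}(t_i-t_j)$. For polynomials $q$ of degree at most $2$, define
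\[
\by=\by(u)=\sum_{i\in I}\frac{D_i}{a_ih(t_i)^2}\,\be_i,\qquad
\bv(q)=\sum_{i\in I}\frac{h(t_i)q(t_i)}{D_i}\,\be_i .
\]
Lagrange interpolation gives $\sum_{i\in I}R(t_i)/D_i=0$ whenever $\deg R\leq 4$. Taking $R=hq$ and $R=q_1q_2$, we obtain
\begin{equation}\label{iso}
\bv(q)\in V_I,\qquad T(\by,\bv(q_1),\bv(q_2))=0 .
\end{equation}
Let $U\subseteq\A^9$ be the dense open set on which these vectors are defined and the linear form
\[
\lambda_u(q)=T(\by,\by,\bv(q))=\sum_{i\in I}\frac{D_i\,q(t_i)}{a_ih(t_i)^3}
\]
is not identically zero. For $u\in U$ write $A=C(\by)$ and $B=\sum y_i$. Consider the two-dimensional subspaces
\[
\ell(u)=\{\bv(q):\lambda_u(q)=0\},\qquad \ell'(u)=\langle \by-B\be_8,\ \be_7-\be_8\rangle
\]
of $V$, and let $f_u$ and $g_u$ be the restrictions of $C$ to them. Thus
\begin{equation}\label{gu}
g_u(\xi,\eta)=A\xi^3+a_7\eta^3-a_8(\eta+B\xi)^3 .
\end{equation}
By \eqref{iso} and the definition of $\ell$, we have $T(\ell,\ell,\ell')=T(\ell,\ell',\ell')=0$. Hence
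\begin{equation}\label{split}
C(\bx+\bx')=f_u(\bx)+g_u(\bx')\qquad(\bx\in\ell(u),\ \bx'\in\ell'(u)).
\end{equation}
When $f_u$ and $g_u$ have non-zero discriminants, the quaternary form $f_u+g_u$ is non-degenerate. Then $\ell\cap\ell'=0$, and $f_u+g_u=0$ is a smooth cubic surface on $X$.

The family has two useful kinds of limit. Since the construction is symmetric in the indices of $I$, the next lemma also holds after any permutation of $I$.

\begin{lemma}\label{LE3}
Let $p$ be any prime and let $x_1,\ldots,x_6\in\Q_p$.

(i) Suppose that $x_1x_2x_3x_4\neq 0$ and $x_3+x_4+x_5+x_6=0$. Then there is a sequence of points $u\in U(\Q_p)$ along which
\[
\langle\by(u)\rangle\to\langle x_1\be_1+x_2\be_2\rangle,\qquad
\ell(u)\to\langle x_3\be_3+\cdots+x_6\be_6,\ \be_5-\be_6\rangle .
\]

(ii) Suppose that $x_1x_2x_3\neq 0$ and $a_ix_i+a_{i+3}x_{i+3}=0$ for $i=1,2,3$. Then there is a sequence of points $u\in U(\Q_p)$ along which $\langle\by(u)\rangle\to\langle x_1\be_1+\cdots+x_6\be_6\rangle$.
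\end{lemma}

\begin{proof}
(i) Fix distinct $t_3,\ldots,t_6$, and put $\phi(t)=\prod_{j=3}^6(t-t_j)$. Take $t_1,t_2$ distinct from these and from each other, and take $\rho\in\Q_p^\ast$. Let $h$ be the monic quadratic with $h(t_1)=\rho\varepsilon$ and $h(t_2)=\varepsilon$, and let $\varepsilon\to 0$. Then $\langle\by\rangle$ tends to $\langle\be_1+r\be_2\rangle$, where
\[
r=-\frac{a_1\rho^2\phi(t_2)}{a_2\phi(t_1)} .
\]
Moreover $\bv(q)$ tends to $\bv_0(q)=\sum_{i=3}^6q(t_i)\be_i/\phi'(t_i)$, and a scalar multiple of $\lambda_u(q)$ tends to $q(t_1)+\rho r\,q(t_2)$.

The map $\bv_0$ is an isomorphism onto $V_{\{3,4,5,6\}}$. Choose $q_0$ with $\bv_0(q_0)=x_3\be_3+\cdots+x_6\be_6$. As $x_3x_4\neq0$, the function $\psi=\phi/q_0^2$ has simple zeros at $t_3$ and $t_4$. So the equation
\[
a_2x_2^3\,\psi(t_1)+a_1x_1^3\,\psi(t_2)=0
\]
has solutions with $t_1\neq t_3$ and $t_2\neq t_4$ arbitrarily close to $(t_3,t_4)$. For such a solution put $\rho=-x_1q_0(t_1)/(x_2q_0(t_2))$. Then $r=x_2/x_1$, and the limit of $\ell$ is spanned by $\bv_0(q_0)$ and $\bv_0((t-t_1)(t-t_2))$. Finally let $(t_1,t_2)\to(t_3,t_4)$. The last vector tends to $(\be_5-\be_6)/(t_5-t_6)$.

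(ii) Take $h=1$ and fix distinct $t_1,t_2,t_3$. For $i\leq 3$ put
\[
E_i=\prod_{j\leq 3,\ j\neq i}(t_i-t_j)^2,\qquad t_{i+3}=t_i-\varepsilon a_ix_i/E_i .
\]
As $\varepsilon\to0$ we have $D_i/\varepsilon\to a_ix_i$ and $D_{i+3}/\varepsilon\to-a_ix_i$. Hence $\by/\varepsilon\to\sum_{i\in I}x_i\be_i$. An arbitrarily small perturbation moves each of these parameters into $U$.
\end{proof}

\begin{lemma}\label{LE4}
There is a closed subscheme $Z\subseteq\A^9_\Z$, with $Z_\Q$ of codimension at least $2$, that has the following property for all large primes $p$. If $u\in U(\Q)\cap\Z^9$ does not reduce into $Z(\F_p)$, then $f_u+g_u$ is isotropic over $\Q_p$.
\end{lemma}

\begin{proof}
Scaling $h$ changes neither $\langle\by\rangle$ nor $\ell$, so these define a rational map from $\A^6\times\PP^2$ to $\PP^5\times\mathrm{Gr}(2,6)$. Let $\Gamma$ be the closure of its graph over $\Z$. Call a point of $\Gamma$ \emph{bad} if $A=B=0$ or if $C$ vanishes identically on $\ell$. The bad points form a closed set, whose image $Z_0$ in $\A^6\times\PP^2$ is closed by properness. We claim that $Z_0$ contains no divisor over $\overline\Q$.

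First consider a point $(\bt,h)$ with $h(t_k)=h(t_l)=0$. Suppose that $t_k$ and $t_l$ differ from each other and from the other four coordinates, and that those four take at least three values. For $i\neq k,l$ the function $y_i/y_k$ is regular and vanishes at this point. Also, $q(t_k)$ is a combination, with regular coefficients, of three of the values $q(t_i)=D_iv_i/h(t_i)$ with $i\neq k,l$. So the coordinate $v_k=h(t_k)q(t_k)/D_k$ of $\bv(q)$ is a combination of these $v_i$, with regular coefficients that vanish at the point. The same holds for $v_l$. Thus every point of $\Gamma$ above $(\bt,h)$ satisfies
\[
\by\in\langle\be_k,\be_l\rangle,\qquad \ell\subseteq V_{I\setminus\{k,l\}} .
\]
It is not bad, by Lemma \ref{LE1}(iii) and because $a_k\neq a_l$. Hence $(\bt,h)\notin Z_0$.

At a general point of an irreducible divisor $D\subseteq\A^6$, at most one pair of coordinates coincide. So the previous paragraph shows that $D\times\PP^2\not\subseteq Z_0$.

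Any other irreducible divisor contains a curve in the fibre $\PP^2$ over a general $\bt$, and this curve meets the line $h(t_1)=0$. It is therefore enough to show that this line avoids $Z_0$. We may suppose that $h(t_i)\neq 0$ for $i\geq 2$. At such a point the rational map is regular, with $\langle\by\rangle=\langle\be_1\rangle$ and
\[
\ell=\Big\{\sum_{i=2}^6c_i\,r(t_i)\,\be_i:\ \deg r\leq 1\Big\},\qquad c_i=\frac{(t_i-t_1)h(t_i)}{D_i}\neq0 .
\]
The line $\PP(\ell)$ lies in $\PP(V_{\{2,\ldots,6\}})$, and it meets the five coordinate hyperplanes in points projectively equivalent to $t_2,\ldots,t_6$. For general $\bt$ it is therefore none of the finitely many lines in Lemma \ref{LE1}(ii). This proves the claim.

Let $Z$ be the union of $\{h=0\}$ and the preimage of $Z_0$. Suppose that $p\nmid 6a_7a_8(a_7-a_8)$ and that $u$ does not reduce into $Z$. Then $f_u$ does not vanish identically modulo $p$ on $\ell\cap\Z_p^8$, so it represents a unit. Scale $\by$ to be primitive. Then $A$ and $B$ are not both divisible by $p$. The cubes of up to four pairwise independent binary linear forms are linearly independent, so \eqref{gu} is not a multiple of a cube modulo $p$. Lemma \ref{LE2} completes the proof.
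\end{proof}

The descent will need two auxiliary primes.

\begin{lemma}\label{LE5}
There are primes $p_0\equiv 2$ and $p_1\equiv 1\pmod 3$, both at least $5$, and non-empty open sets $\Omega_{p_j}\subseteq U(\Q_{p_j})$ for $j=0,1$, with the following properties.

(i) If $u\in\Omega_{p_j}$, then $g_u$ is isotropic over $\Q_{p_j}$, and $\sqrt{\disc g_u}$ generates the unramified quadratic extension of $\Q_{p_j}$.

(ii) If $u\in\Omega_{p_0}$, then $\disc f_u$ is non-zero and has odd valuation.
\end{lemma}

\begin{proof}
These conditions are open in $(\langle\by\rangle,\ell)$. So it suffices to satisfy them at a limit given by Lemma \ref{LE3}(i). We take $(x_1,\ldots,x_6)=(s',1-s',s,1-s,0,-1)$, with $s,s'\neq 0,1$.

The form $A\xi^3+a\eta^3-a'(\eta+\xi)^3$ has discriminant
\[
\delta_{a,a'}(A)=-27\big((a-a')^2A^2-2aa'(a+a')A+a^2a'^2\big).
\]
If $aa'(a-a')\neq0$, this quadratic in $A$ has two distinct roots, both in $\Q(\sqrt{aa'})$. The limits of $f_u$ and $g_u$ have discriminants
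\[
\delta_1(s)=\delta_{a_5,a_6}\big(a_3s^3+a_4(1-s)^3\big),\qquad
\delta_2(s')=\delta_{a_7,a_8}\big(a_1s'^3+a_2(1-s')^3\big).
\]
Over $\Q(\sqrt{a_5a_6})$, the polynomial $\delta_1$ is a product of two coprime cubics. It therefore has a root $\theta$ of odd multiplicity and of odd degree over that field. By \eqref{nonsquare} we have $\omega\notin\Q(\theta)$. Chebotarev's theorem then gives infinitely many primes $p_0\equiv2\pmod 3$ such that $\Q(\theta)$ embeds in $\Q_{p_0}$. For each of them, $\delta_1(s)$ has odd valuation for suitable $s$ near $\theta$.

In the same way $\delta_2$ has a root of odd multiplicity. By Weil's bound, modulo every large prime it takes a value that is a quadratic non-residue. A binary cubic form whose discriminant is a non-residue has a simple root modulo the prime, and this root lifts. So (i) can be arranged at every large prime.
\end{proof}

\section{The local conditions}

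For a two-element subset $S$ of $I$, and for a partition $\pi$ of $I$ into three pairs, put
\[
W_S=V_{S\cup\{7,8\}}\oplus V_{I\setminus S},\qquad
W_\pi=\{\bx\in V:\ a_ix_i+a_jx_j=0\ \text{for all}\ \{i,j\}\in\pi\}.
\]
These spaces have dimensions $6$ and $4$. They correspond to the two parts of Lemma \ref{LE3}.

\begin{proposition}\label{PR1}
For every prime $p$, the form $C$ is isotropic over $\Q_p$ on at least one of the spaces $W_S$ and $W_\pi$.
\end{proposition}

We first examine systems in three and four variables.

\begin{lemma}\label{LE6}
Let $p\geq5$, and let $c_1,\ldots,c_4\in\Q_p^\ast$ have valuations $w_1\geq w_2\geq w_3\geq w_4$. Suppose that $c_1\neq c_2$, and put $\gamma=\nu(c_1-c_2)$. For $m=3,4$, let $G_m$ be the restriction of $\sum_{i\leq m}c_ix_i^3$ to the hyperplane $\sum_{i\leq m}x_i=0$.

(i) If $G_3$ is not isotropic, then $2\gamma\leq 3w_2-w_3$. In particular, $\gamma=w_2$ if $w_2=w_3$.

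(ii) If $G_3$ is not isotropic and $\gamma\equiv w_3\pmod 3$, then $G_3$ represents every element whose valuation is congruent to $w_3$ modulo $3$.

(iii) If $\gamma\equiv w_3\equiv w_4\pmod 3$, then $G_4$ is isotropic.
\end{lemma}

\begin{proof}
We may assume that $c_3=1$, so that $\gamma\geq w_2\geq w_3=0$. In the coordinates $(x,y,z)=(x_1,x_3,x_4)$ we have
\[
G_3=\Phi(x,y)+y^3,\qquad G_4=\Phi(x,y+z)+y^3+c_4z^3,
\]
where $\Phi(x,y)=(c_1-c_2)x^3-c_2(3x^2y+3xy^2+y^3)$.

(i) The cubic $G_3(x,1)$ is irreducible, so its Newton polygon is a single segment. The coefficient of $x^2$ gives $3w_2\geq 2\gamma+\nu(1-c_2)\geq2\gamma$.

(ii) By (i), the form $\Phi_0(x,y)=\Phi(p^{-\gamma/3}x,y)$ has integral coefficients, and that of $x^3$ is a unit. We claim that $\Phi_0+y^3$ does not reduce to a form $c(x+ry)^3$. If $\gamma>0$, then $w_2\geq2\gamma/3$. So the coefficient of $xy^2$ reduces to $0$, while that of $y^3$ does not. If $\gamma=0$, then $c_2$ is a unit, and comparing coefficients would give $cr\equiv cr^2\equiv-c_2$ and $cr^3\equiv1-c_2$, which is absurd. By Lemma \ref{LE2}, the form $\Phi_0+y^3$ has irreducible reduction and represents every unit.

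(iii) We may assume that $G_3$ is not isotropic. After rescaling $x$ and $z$, the form $G_4$ becomes
\[
G=\Phi_0(x,y+\theta z)+y^3+dz^3,
\]
where $d$ is a unit and $\theta=p^{-w_4/3}\in\Z_p$. It suffices to find a non-singular zero of the reduction $\overline G$. If $p\mid\theta$, then $\overline G=0$ is a smooth curve of genus one and we are done. So let $\theta=1$.

The polar conic of $\overline G$ at $(x_0,y_0,z_0)$ has the shape $Q(x,y+z)+3y_0y^2+3dz_0z^2$. Suppose it vanishes identically. The coefficients of $yz$, $y^2$ and $z^2$ give $y_0=z_0=0$, and then that of $x^2$ gives $x_0=0$. So $\overline G$ is non-degenerate, and projection from any singular zero over $\F_p$ produces a non-singular one. If $\overline G$ had no zero at all, it would be a product of three independent conjugate linear forms. As in Lemma \ref{LE1}(iii) this is impossible, because the polar conic at $(1,0,0)$ involves only $x$ and $y+z$.
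\end{proof}

\begin{proof}[Proof of Proposition \ref{PR1}]
For any partition $\pi$, the vectors $\be_7-\be_8$ and $\be_i-\be_j$, with $\{i,j\}\in\pi$, lie in a common space $W_S$. On their span $C$ is a diagonal form $C_\pi$, with coefficients $a_7-a_8$ and $a_i-a_j$.

\emph{The case $p\equiv2\pmod3$.} Two coefficients of $C_\pi$ have congruent valuations modulo $3$, and every unit is a cube. So $C_\pi$ is isotropic.

\emph{The case $p=3$.} We read valuations modulo $3$. There are three cube classes of each valuation, and those of the units are represented by $1,2,4$. The form $x^3+2y^3$ takes every value in $\pm3+9\Z_3$. Hence a diagonal form is isotropic if two of its coefficients lie in the same cube class, or if it has coefficients of valuations $\mu,\mu,\mu+1$. It follows that an anisotropic diagonal quaternary form has three coefficients of some valuation $\mu$, lying in distinct cube classes, and one of valuation $\mu+2$.

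Suppose that no $C_\pi$ is isotropic, and put $\kappa=\nu(a_7-a_8)$. Then each $\pi$ is of one of two kinds.
\begin{itemize}
\item Its three differences $a_i-a_j$ lie in the three cube classes of valuation $\kappa+1$.
\item One difference has valuation $\kappa+2$, and the other two lie in the two cube classes of valuation $\kappa$ that do not contain $a_7-a_8$.
\end{itemize}
Partitions with a pair in common are of the same kind, so all partitions are of the same kind. In either case we obtain a colouring of the $15$ pairs in $I$ by three colours, such that disjoint pairs have different colours. A family of mutually intersecting pairs has at most five members, with equality only if it consists of all pairs through one index. So each colour class is such a family. But any two such families have a pair in common, a contradiction.

\emph{The case $p\equiv1\pmod 3$.} Put $w(i)=\nu(a_i)$. Every $V_K$ with $|K|=3$ lies in some $W_S$, so we may assume that $C$ is not isotropic on any of them. By Lemma \ref{LE6}(i), for distinct indices $i,j,k$,
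\begin{equation}\label{tie}
w(i)\geq w(j)=w(k)\quad\text{implies}\quad\nu(a_i-a_j)=w(j).
\end{equation}
Call a quadruple $(i,j,k,l)$ of distinct indices \emph{balanced} if
\[
w(i)\geq w(j)\geq w(k)\geq w(l),\qquad \nu(a_i-a_j)\equiv w(k)\equiv w(l)\pmod3 .
\]
By Lemma \ref{LE6}(iii), $C$ is then isotropic on $V_{\{i,j,k,l\}}$.

We show that a balanced quadruple exists. List the indices as $i_1,\ldots,i_8$ in non-increasing order of $w$. Three of the seven numbers
\[
\nu(a_{i_1}-a_{i_2}),\ w(i_3),\ \ldots,\ w(i_8)
\]
are congruent modulo $3$. If the first number is among them, we are done. Otherwise they are $w(j)\geq w(k)\geq w(l)$, say. We have $\nu(a_{i_1}-a_j)=w(j)$, trivially if $w(i_1)>w(j)$, and by \eqref{tie} for $i_1,j,i_2$ if not. So $(i_1,j,k,l)$ is balanced.

Now let $(i,j,k,l)$ be any balanced quadruple, and let $K$ be its underlying set. Unless $|K\cap I|=3$, the space $V_K$ lies in some $W_S$. So let $K\cap I=\{s_1,s_2,s_3\}$, listed in the order of the quadruple. Then $s_3\in\{k,l\}$. Write $I\setminus K=\{r_1,r_2,r_3\}$, with $w(r_1)\geq w(r_2)\geq w(r_3)$. There are three possibilities.

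(a) Suppose that $w(r_1)>w(s_3)$. Then $C(\be_{r_1}-\be_{s_3})$ has valuation $w(s_3)$. By Lemma \ref{LE6}(ii), its negative is a value of $C$ on $V_{K\setminus\{s_3\}}$. This gives a zero in $W_S$ for $S=\{s_1,s_2\}$.

(b) Suppose that $w(r_1)\leq w(s_3)$, and that $w(r_m)=w(s_m)$ for some $m$. Then $w$ is constant on the four indices $s_m,\ldots,s_3,r_1,\ldots,r_m$. By \eqref{tie} they form a balanced quadruple. It is contained in $I$, so there is a zero in some $W_S$.

(c) Suppose that $w(r_1)\leq w(s_3)$, and that $w(r_m)<w(s_m)$ for all $m$. Let $\pi$ consist of the pairs $\{s_m,r_m\}$. For such a pair $\{s,r\}$ put $\rho=a_s/a_r\in p\Z_p$. On $W_\pi$ we have $x_r=-\rho x_s$, whence
\[
a_sx_s^3+a_rx_r^3=a_s'(x_s+x_r)^3,\qquad a_s'=a_s\frac{1+\rho}{(1-\rho)^2}.
\]
Thus on $W_\pi$ we have a system of the original shape in five variables, with coefficients $a'_{s_1},a'_{s_2},a'_{s_3},a_7,a_8$. By Lemma \ref{LE6}(iii), it is enough to check that $(i,j,k,l)$ remains balanced for these coefficients. Their valuations have not changed. If $s\in\{i,j\}$, then $w(r)\leq w(s_3)\leq w(k)$, and Lemma \ref{LE6}(i) gives
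\[
\nu(a_s'-a_s)\geq 2w(s)-w(r)\geq w(j)+\max\{1,\,w(j)-w(k)\}>\nu(a_i-a_j).
\]
So $\nu(a_i-a_j)$ has not changed either.
\end{proof}

\begin{corollary}\label{CO2}
For every prime $p$ there is a non-empty open subset of $U(\Q_p)$ on which $f_u+g_u$ is isotropic over $\Q_p$.
\end{corollary}

\begin{proof}
By Proposition \ref{PR1} and Lemma \ref{LE1}(i), one of the spaces $W_S$, $W_\pi$ contains a $p$-adic zero $\bx$ of $C$ such that $x_1\cdots x_6\neq0$ and $a_7x_7^2\neq a_8x_8^2$. By Lemma \ref{LE3}, the vector $\sum_{i\in I}x_i\be_i$ is a limit of vectors $\xi\by(u)+\bv$ with $\bv\in\ell(u)$. Any given accuracy is achieved on a non-empty open set of parameters $u$. The polynomial
\[
\eta\longmapsto f_u(\bv)+g_u(\xi,\eta)=C(\xi\by+\bv)+a_7\eta^3-a_8(\eta+B\xi)^3
\]
is then close to
\[
\sum_{i\in I}a_ix_i^3+a_7\eta^3-a_8\Big(\eta+\sum_{i\in I}x_i\Big)^3 .
\]
The latter vanishes at $\eta=x_7$, with derivative $3(a_7x_7^2-a_8x_8^2)\neq 0$. By Hensel's lemma the former has a root as well.
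\end{proof}

\section{The descent}

This section is independent of the two preceding ones. The argument is a variant of that in \cite{SD}. Our hypotheses on the discriminants exclude diagonal forms, and they allow us to work over $\Q$ throughout.

\begin{proposition}\label{PR2}
Let $f_1,f_2$ be binary cubic forms over $\Q$, with non-zero discriminants $\Delta_1,\Delta_2$. Suppose that

(i) $f_1(z_1,z_2)+f_2(z_3,z_4)$ is isotropic over every $\Q_p$;

(ii) $\Delta_1$, $\Delta_2$ and $-3$ are independent in $\Q^\ast/\Q^{\ast2}$;

(iii) there is a prime $p_0\geq5$, with $p_0\equiv2\pmod3$, at which $\Delta_1$ has odd valuation, $f_2$ is isotropic, and $\sqrt{\Delta_2}$ generates the unramified quadratic extension.

\noindent Then $f_1+f_2$ is isotropic over $\Q$.
\end{proposition}

We begin with a single binary cubic form $f$ of discriminant $\Delta\neq0$. Let $M$ be its stabilizer in $\mathrm{SL}_2$. This group has order $3$ and permutes the roots of $f$ cyclically. The Galois group acts on $M$ through the quadratic character attached to $\Delta$, and on $M^\ast=\mathrm{Hom}(M,\mu_3)$ through that attached to $-3\Delta$. The roots of $f$ form a torsor under $M$. Its class $\alpha\in H^1(\Q,M)$ vanishes over a field exactly when $f$ is isotropic there.

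For $\tau\neq0$, let $E_\tau$ be the Jacobian of the curve
\[
Y_\tau:\quad f(x,y)=\tau z^3 .
\]
The group $M$ acts on $Y_\tau$ without fixed points, hence by translations. So $M\subset E_\tau$, and we obtain an isogeny $\varphi:E_\tau\to E_\tau'=E_\tau/M$ whose dual $\hat\varphi$ has kernel $M^\ast$. The points of $Y_\tau$ with $z=0$ form the torsor above. Therefore the class of $Y_\tau$ is the image of $\alpha$ in $H^1(\Q,E_\tau)$.

For $\tau\in\Q_p^\ast$ put
\[
L_p(\tau)=\ker\big(H^1(\Q_p,M)\to H^1(\Q_p,E_\tau)\big)\cong E_\tau'(\Q_p)/\varphi E_\tau(\Q_p).
\]
This space depends only on $\tau$ modulo cubes, and it contains $\alpha$ if and only if $Y_\tau(\Q_p)\neq\emptyset$. We write $h^0_p(M)=\dim_{\F_3}H^0(\Q_p,M)$. For $p\neq3$, one has
\begin{equation}\label{euler}
\dim H^1(\Q_p,M)=h^0_p(M)+h^0_p(M^\ast),\qquad \dim H^1_{\mathrm{ur}}(\Q_p,M)=h^0_p(M).
\end{equation}
See \cite[Chapter I]{Mil} for these formulae and for the duality theorems used below.

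\begin{lemma}\label{LE7}
Let $p\geq5$. Suppose that $f$ has coefficients in $\Z_p$ and unit discriminant.

(i) If $\tau$ is a unit, then $L_p(\tau)=H^1_{\mathrm{ur}}(\Q_p,M)$.

(ii) We have $\dim L_p(p)=h_p^0(M^\ast)$ and $L_p(p)\cap H^1_{\mathrm{ur}}(\Q_p,M)=0$.
\end{lemma}

\begin{proof}
Part (i) holds because $E_\tau$ has good reduction.

For (ii), take $\tau=p$. Let $\sigma$ be the automorphism of $E_\tau$ of order $3$ induced by $z\mapsto\omega z$. It fixes $M$ pointwise, so $M=\ker(1-\sigma)$. As $(1-\sigma)^2=-3\sigma$, the kernel of $1-\sigma$ on $E'_\tau$ is $\varphi(E_\tau[3])=M^\ast$. The curve $E_\tau$ is the twist of $E_1$ by the cube root of $p$, so inertia acts on the $3$-power torsion of $E_\tau$ and of $E_\tau'$ through $\langle\sigma\rangle$. The inertia invariants are thus $M$ and $M^\ast$ respectively.

Since $p\neq3$, the group $E'_\tau(\Q_p)/\varphi E_\tau(\Q_p)$ is generated by points of $3$-power order, that is, by $M^\ast(\Q_p)$. A non-zero point of $M^\ast$ has no preimage under $\varphi$ that is fixed by inertia. Hence $M^\ast(\Q_p)$ maps isomorphically onto $L_p(p)$, and every non-zero class in the image is ramified.
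\end{proof}

\begin{proof}[Proof of Proposition \ref{PR2}]
We may assume that the $f_i$ have integer coefficients and that neither is isotropic over $\Q$. Objects attached to $f_i$ carry the index $i$. Thus $\alpha_i\neq0$. Let $\chi_1,\chi_2,\epsilon$ be the quadratic characters attached to $\Delta_1,\Delta_2,-3$.

Let $(\tau_p)$ be a collection of elements $\tau_p\in\Q_p^\ast$, almost all equal to $1$. Let $\Sel_i\subseteq H^1(\Q,M_i)$ be the finite group defined by the local conditions $L_{i,p}(\tau_p)$. Let $\Sel_i^\ast\subseteq H^1(\Q,M_i^\ast)$ be the group defined by their annihilators under local duality. Put
\[
e_i=\dim\Sel_i-\dim\Sel_i^\ast .
\]
By the Greenberg--Wiles formula \cite[Theorem 2.19]{DDT}, altering one $\tau_p$ changes $e_i$ by the same amount as it changes $\dim L_{i,p}(\tau_p)$.

Call the collection \emph{admissible} if $\alpha_i\in\Sel_i$ for $i=1,2$. Admissible collections exist. Indeed, for $p\nmid6\Delta_1\Delta_2$ we may take $\tau_p=1$. For the remaining $p$, the smooth surface $f_1+f_2=0$ has a $\Q_p$-point, hence one with $f_1\neq0$. We take $\tau_p$ to be the value of $f_1$ there, noting that $-1$ is a cube.

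Call $p$ \emph{unused} if $p\nmid6\Delta_1\Delta_2$ and $\tau_p=1$. To \emph{twist} at an unused prime is to replace $\tau_p$ by $p$. By Lemma \ref{LE7} this adds $h_p^0(M_i^\ast)-h_p^0(M_i)$ to $e_i$. It preserves admissibility if $\alpha_1$ and $\alpha_2$ vanish at $p$. We modify an admissible collection in four steps, and then apply Theorem O.

\emph{Step 1: we arrange that $e_1\equiv e_2\pmod2$.} Both $M_1$ and $M_1^\ast$ are ramified at $p_0$, so $H^1(\Q_{p_0},M_1)=0$ by \eqref{euler}. Also $\alpha_2$ vanishes at $p_0$. Hence we may alter $\tau_{p_0}$ freely, without affecting $e_1$ or admissibility. Over $\Q_{p_0}$, the form $f_2$ is equivalent to a scalar multiple of $x(x^2-dy^2)$, with $d$ a non-square unit. By Lemma \ref{LE7}, $\dim L_{2,p_0}(\tau_{p_0})$ takes both of the values $h^0_{p_0}(M_2)=0$ and $h^0_{p_0}(M_2^\ast)=1$. One of them gives the required parity.

\emph{Step 2: we arrange that $e_1=e_2=1$.} Let $N$ be the field generated by $\omega$ and the roots of $f_1f_2$. Its degree over $\Q(\omega,\sqrt{\Delta_1},\sqrt{\Delta_2})$ is odd. So by (ii), $\Gal(N/\Q)$ contains an involution on which $\epsilon=-1$ and on which $\chi_1,\chi_2$ take any prescribed signs. Let $p$ be an unused prime with this Frobenius element. An involution fixes a root of each $f_i$, so both $\alpha_i$ vanish at $p$. Twisting at $p$ adds $-\chi_i(p)$ to $e_i$. We can therefore add any of the vectors $(\pm1,\pm1)$ to $(e_1,e_2)$, and by Step 1 we can reach $(1,1)$.

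\emph{Step 3: we arrange that $\Sel_1^\ast=\Sel_2^\ast=0$.} Suppose that $\beta^\ast\in\Sel_1^\ast$ is non-zero. As $e_1=1$, there is a class $\beta\in\Sel_1$ independent of $\alpha_1$. Let $K=\Q(\omega,\sqrt{\Delta_1})$. Restriction to $K$ is injective, and it turns $\alpha_1,\beta,\beta^\ast$ into homomorphisms $\Gal(\overline\Q/K)\to\F_3$. These are linearly independent, since $\Gal(K/\Q)$ acts on the first two by $\chi_1$ and on the third by $\epsilon\chi_1$. They cut out an extension of $K$ of degree $27$, which is linearly disjoint from the quadratic extension $K(\sqrt{\Delta_2})$. By Chebotarev's theorem there is an unused prime $p$ with
\[
\epsilon(p)=\chi_1(p)=1,\qquad \chi_2(p)=-1,
\]
at which $\alpha_1$ vanishes while $\beta$ and $\beta^\ast$ do not.

Twist at $p$. Since $H^1(\Q_p,M_2)=0$, nothing changes for $i=2$. The collection stays admissible, and $e_1$ stays equal to $1$. Let $\gamma$ belong to the new group $\Sel_1$. Its local pairing with $\beta^\ast$ vanishes at every place other than $p$, and hence also at $p$ by reciprocity. The class $\beta^\ast$ spans $H^1_{\mathrm{ur}}(\Q_p,M_1^\ast)$, so $\gamma$ is unramified at $p$. By Lemma \ref{LE7}(ii), $\gamma$ vanishes at $p$. Thus the new $\Sel_1$ is contained in the old one and omits $\beta$. As $e_1$ is unchanged, $\dim\Sel_1^\ast$ has decreased.

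We repeat this until $\Sel_1^\ast=0$, and then do the same for $i=2$. At the end,
\begin{equation}\label{minimal}
\Sel_i=\langle\alpha_i\rangle,\qquad \Sel_i^\ast=0\qquad(i=1,2).
\end{equation}

\emph{Step 4: we realize the collection by a rational number.} Let $\Sigma$ be the finite set of primes that are not unused, and put $m=\prod_{p\in\Sigma}p^{\nu(\tau_p)}$. We seek a prime $q\notin\Sigma$ such that
\[
q\in(\tau_p/m)\,\Z_p^{\ast3}\quad(p\in\Sigma),\qquad \epsilon(q)=1,\qquad\chi_1(q)=\chi_2(q)=-1 .
\]
For a suitable modulus $R$, the first group of conditions prescribes the image of $q$ in a quotient of $(\Z/R\Z)^\ast$ of exponent $3$. By (ii), the others prescribe its image in a quotient of exponent $2$. So $q$ exists by Dirichlet's theorem.

Put $\tau=mq$. Then $L_{i,p}(\tau)=L_{i,p}(\tau_p)$ for every $p$. This is clear for $p\in\Sigma$. It holds at $q$ because $H^1(\Q_q,M_i)=0$, and at the remaining primes by Lemma \ref{LE7}(i).

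\emph{Conclusion.} Fix $i$, and let $E=E_{i,\tau}$. By Tate's local duality, $\Sel_i$ and $\Sel_i^\ast$ are the Selmer groups of $\varphi$ and $\hat\varphi$. Neither $M_i$ nor $M_i^\ast$ has a non-zero rational point. So $E(\Q)[3]=0$, and the sequence
\[
0\to\Sel_i\to\Sel_3(E)\to\Sel_i^\ast
\]
is exact. By \eqref{minimal}, the group $\Sel_3(E)$ has order $3$.

Suppose that $\Sha(E)[3]\neq0$. Then $E$ has rank $0$ and $\Sha(E)[3]$ has order $3$. If $\Sha(E)[3^\infty]$ were finite, Cassels' alternating pairing \cite{Cas} would make $\dim\Sha(E)[3]$ even. So $\Sha(E)[3^\infty]\cong\Q_3/\Z_3$, and the $3^\infty$-Selmer group has corank $1$. This contradicts Theorem O.

Hence $\Sha(E)[3]=0$, and the curve $Y_{i,\tau}$ has a rational point. At this point $z\neq0$, because $f_i$ is not isotropic. So both $f_1$ and $f_2$ represent $\tau$, and therefore also $-\tau$.
\end{proof}

\section{Completing the proofs}

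\begin{proof}[Proof of Theorem \ref{TH1}]
Setting the surplus variables to zero, we may assume that $n=8$. If some $a_i$ vanishes, we solve the cubic equation in the other seven variables by Theorem B, and then solve the linear equation for $x_i$. Otherwise we rescale the variables so that all $b_i=1$, and clear denominators. Suppose that $X(\Q)=\emptyset$, so that \S2 and \S3 apply.

Let $Z$ be as in Lemma \ref{LE4}, and let $p_0,p_1$ be as in Lemma \ref{LE5}. Let $\Sigma$ be a finite set of primes containing $p_0$ and $p_1$, so large that for $p\notin\Sigma$ Lemma \ref{LE4} applies and $Z(\F_p)\neq\F_p^9$. For $p=p_0,p_1$ take $\Omega_p$ from Lemma \ref{LE5}. For the other $p\in\Sigma$, let $\Omega_p$ be the open set given by Corollary \ref{CO2}. The substitutions $(\bt,h(t))\mapsto(c\bt,c'h(t/c))$ change neither $\langle\by\rangle$ nor $\ell$, so we may suppose that each $\Omega_p$ meets $\Z_p^9$.

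Since $Z_\Q$ has codimension at least $2$, Ekedahl's sieve (\cite{Eke}, see also \cite[Lemmas 20 and 21]{PS}) applies. It provides $u\in\Z^9$ that lies in $\Omega_p$ for every $p\in\Sigma$ and does not reduce into $Z(\F_p)$ for any $p\notin\Sigma$.

We check the hypotheses of Proposition \ref{PR2} for $f_1=f_u$ and $f_2=g_u$. Hypothesis (i) follows from Lemma \ref{LE4}, Lemma \ref{LE5}(i) and Corollary \ref{CO2}. Lemma \ref{LE5} gives (iii), and shows that $\Delta_1\Delta_2\neq0$. For (ii), suppose that $\Delta_1^a\Delta_2^b(-3)^c$ is a square. The valuation at $p_0$ shows that $a$ is even. In $\Q_{p_1}$ the number $-3$ is a square and $\Delta_2$ is not, so $b$ is even. Then $c$ is even too.

Thus $f_u+g_u$ is isotropic over $\Q$. By \eqref{split} and the remark following it, $X(\Q)\neq\emptyset$. This contradiction proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CO1}]
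We may assume that $n=7$. Put $a_8=-A$ and $b_8=-B$, and let $X\subseteq\PP^6$ be the cubic hypersurface defined by \eqref{system} in eight variables. It has a rational point by Theorem \ref{TH1}. At a singular point of $X$ we have $a_ix_i^2=\mu b_i$ for all $i$, with $\mu\neq0$. There are finitely many such points, and at each of them the Hessian has rank at least $6$. So $X$ is geometrically integral and is not a cone. By \cite[Proposition 1.3]{CTS}, the set $X(\Q)$ is Zariski dense. In particular it contains a point with $x_8=1$.
\end{proof}

\section{Further remarks}

Partitions of the variables alone cannot prove Theorem \ref{TH1}. Take all $b_i=1$, divide the eight indices into non-empty sets $K$ and $K'$, and pick $i\in K$ and $j\in K'$. Let $p\equiv1\pmod3$, and let $c$ be a non-cube modulo $p$. Suppose that $p^3$ divides $a_i$ and $a_j$, and that the other six coefficients are congruent to $1,c,p,pc,p^2,p^2c$ modulo $p^3$. As in the example of \S1, $C$ is then not isotropic over $\Q_p$ on $V_K\oplus V_{K'}$. By using a different prime for each partition, one can make this happen for all partitions at once.

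Theorem O is used only at the end of \S4. It rules out an elliptic curve over $\Q$ with $j$-invariant $0$, rank $0$ and $\Sha[3^\infty]\cong\Q_3/\Z_3$. The rest of the proof is independent of \cite{OAI}.

We have not treated systems in which fewer than eight of the $b_i$ are non-zero. Nor have we proved the Hasse principle for \eqref{system} when $n=6$ or $7$, where there are too few variables for the family of \S2. The Hasse principle for a general non-singular cubic form in eight variables also remains out of reach of this method. Our parametrization uses the fact that all polar quadrics of $C$ are diagonal in one basis, and we know of no substitute for it in general.

\end{document}
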